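\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

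\begin{document}

\begin{center}
{\Large\bf Reeb fields near Sasakian structures and\\[2mm]
counterexamples to the $n$-or-infinity conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
When a compact Sasakian manifold has finitely many closed Reeb orbits,
their number is dictated by topology; on $S^{2n-1}$ it is $n$. Wang, Hu
and Long conjectured that, likewise, every compact strictly convex
$C^3$ hypersurface in $\R^{2n}$ has either $n$ or infinitely many closed
characteristics. For $n=2$ this is a theorem of Hofer, Wysocki and
Zehnder. We disprove the conjecture for all $n\geq 3$: every integer
$N\geq n$ is the number of closed characteristics of a strictly convex
hypersurface of class $C^{2n-3}$, which is $C^\infty$ away from $N-n$
circles. The construction applies to any Sasakian manifold whose Reeb
flow generates a torus of dimension at least three. It also gives
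Hamiltonian diffeomorphisms of $\C P^m$, $m\geq 2$, of class $C^{2m-2}$
with any number $N\geq m+1$ of periodic points. Thus the Hofer--Zehnder
conjecture, with fixed points counted geometrically, fails in every
finite smoothness class. The $C^\infty$ case remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

An ellipsoid in $\R^{2n}$ carries either $n$ or infinitely many closed
characteristics. In \cite{WHL}, W. Wang, X. Hu and Y. Long proposed that
this alternative should persist for all convex energy levels:

\medskip

\noindent{\bf The $n$-or-infinity Conjecture:} A compact strictly convex
hypersurface of class $C^3$ in $\R^{2n}$ has either exactly $n$ or
infinitely many closed characteristics.

\medskip

Here and below, closed orbits are counted as subsets, so iterates are
not counted.

For $n=2$ the statement was proved by H. Hofer, K. Wysocki and
E. Zehnder (\cite{HWZ}), using a theorem of J. Franks (\cite{Fr}). It
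is now known for all smooth Reeb flows on $S^3$ (\cite{CHHL}). In higher
dimension, E. \c Cineli, V. Ginzburg and B. G\"urel showed that a smooth
strictly convex hypersurface has at least $n$ closed characteristics.
They also proved the alternative when all closed characteristics are
non-degenerate and either the hypersurface is centrally symmetric
(\cite{CGG1}) or $n=3$ (\cite{CGG2}).

The same alternative holds throughout Sasakian geometry. On a compact
Sasakian manifold with finitely many closed Reeb orbits, their number is
the total Betti number of a quasi-regular quotient
(\cite{Ru,GNT,OV}). M. Abreu and L. Macarini showed that the number of
closed orbits is similarly fixed for non-degenerate lacunary contact
forms, and they observe that all known contact forms with finitely many
closed orbits are of this kind (\cite{AM}).

Our first main result shows that a finite number of closed orbits need
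not be the topological one. We write $C^\sigma$ for the H\"older class
with a non-integer exponent $\sigma$.

\begin{theorem}\label{convex}
Let $n\geq 3$, $N\geq n$ and $2<\sigma<2n-2$. There exists a compact
hypersurface $\Sigma\subset\R^{2n}$ of class $C^\sigma$, with positive
definite second fundamental form, which has exactly $N$ closed
characteristics. It is $C^\infty$ outside $N-n$ of them, it is centrally
symmetric, and it can be chosen arbitrarily $C^\sigma$-close to the
round sphere.
\end{theorem}

In particular $\Sigma$ can be taken of class $C^{2n-3}$. As
$2n-3\geq 3$, the conjecture is false for every $n\geq 3$.

The only property of the sphere that we use is its torus symmetry, and
the general statement is as follows.

\begin{theorem}\label{sasaki}
Let $M$ be a compact connected Sasakian manifold with contact form
$\eta$ and with exactly $b<\infty$ closed Reeb orbits. Assume that the
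closure of the Reeb flow is a torus of dimension $k\geq3$. Let $N\geq b$
and $2<\sigma<2k-2$. Then there are functions $f$, arbitrarily
$C^\sigma$-close to $1$, such that the Reeb field of $f\eta$ has exactly
$N$ closed orbits.
\end{theorem}

The conjecture has an older relative for maps. Hofer and Zehnder
conjectured that a Hamiltonian diffeomorphism with more fixed points
than the Arnold conjecture requires has infinitely many periodic points
(\cite[p. 263]{HZ}). For $\C P^1$ this is Franks' theorem, which holds
even for area-preserving homeomorphisms. E. Shelukhin proved it for
$\C P^m$, among other manifolds, when each fixed point is weighted by
the dimension of its local Floer homology (\cite{Sh}). Our second main
result shows that in finite smoothness the weights cannot be dropped.

\begin{theorem}\label{maps}
Let $m\geq2$, $N\geq m+1$ and $2<\sigma<2m$. There is an autonomous
Hamiltonian of class $C^\sigma$ on $\C P^m$, smooth outside $N-m-1$
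points, whose time-one map has exactly $N$ periodic points, all of them
fixed.
\end{theorem}

For the proofs, we pass to a quasi-regular quotient. There a generic
Sasakian Reeb field induces a Hamiltonian flow which is linear on the
orbits of a torus. We show that such a flow can be stopped at a single
point without creating a periodic orbit on any energy level (Theorem
\ref{local}). The circle over this point is a new closed Reeb orbit. To
stop the flow we redistribute time along each invariant torus, leaving
its mean velocity unchanged. This is done at a sequence of shrinking
scales, by solving the Hamilton--Jacobi equation exactly at each scale.

Several ideas are borrowed. Linear flows on a torus stopped at one point
go back to Stepanoff, see \cite{Ox}. Taking limits of conjugates of a
torus action is the method of Anosov and Katok (\cite{AK}), and lifting
Hamiltonians to Reeb fields with few closed orbits comes from
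\cite{Ka1,AGZ}. Our final change of coordinates resembles the one in
Katok's slow-down construction (\cite{Ka2}). If the contact condition is
dropped, closed characteristics can be created and destroyed with
Hamiltonian plugs (\cite{Gi,GG}), but plugs destroy the contact type
property and cannot be used here.

Our examples have any prescribed finite smoothness once the dimension is
large enough, but we do not obtain $C^\infty$ examples. We leave the
$C^\infty$ versions of both conjectures open. Remark \ref{sharp}
explains why the exponents above are the limit of this construction.

\section{Contact forms and torus actions}

This section fixes the terminology and reduces the geometry to a linear
model. For Sasakian manifolds we refer to \cite{BG}.

\subsection{Tori of Reeb type}

\begin{definition}
Let $(M,\eta)$ be a compact connected manifold with a smooth contact
form, and $R$ its Reeb field. A compact torus $G$ acting effectively on
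$M$ is {\bf of Reeb type} if it preserves $\eta$ and $R\in\Lie(G)$. We
denote by $b(G)$ the number of one-dimensional $G$-orbits.
\end{definition}

\begin{remark}\label{dense}
Since $R$ has no zeros, $G$ has no fixed points. If $Y\in\Lie(G)$
generates a dense subgroup, the closures of its trajectories are the
$G$-orbits. Hence $Y$ has exactly $b(G)$ closed orbits.
\end{remark}

\begin{example}\label{examples}
\begin{enumerate}
\item[(i)] The Reeb flow of a compact Sasakian (or K-contact) manifold
is isometric. Its closure $G$ is a torus of Reeb type, and $b(G)$ is the
number of closed Reeb orbits.
\item[(ii)] On the round sphere $S^{2n-1}\subset\C^n$ the diagonal torus
is of Reeb type, with $\dim G=b(G)=n$.
\item[(iii)] Let $M$ be the unit cotangent bundle of the round $S^n$,
$n\geq2$, and $\ell=\lfloor (n+1)/2\rfloor$. The geodesic flow and a
maximal torus of $SO(n+1)$ generate a torus of Reeb type of dimension
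$\ell+1$. Its one-dimensional orbits correspond to the oriented
invariant great circles, so $b(G)=2\ell$.
\end{enumerate}
\end{example}

The Hamiltonian field of a function $H$ on a symplectic manifold is
defined by $i_{X_H}\Omega=-dH$. All our Hamiltonians are at least $C^2$,
so their trajectories are unique.

\begin{claim}\label{lift}
Suppose that the Reeb field $R_0$ of a contact form $\eta_0$ generates a
free circle action, with quotient $(X,\Omega)$, where $\Omega$ pulls
back to $d\eta_0$. Let $h>0$ be a $C^2$ function on $X$. Then the Reeb
field of $\eta_0/h$ projects to $X_h$.
\end{claim}

\begin{proof}
Let $Y$ be the lift of $X_h$ with $\eta_0(Y)=h$. Then $i_Yd\eta_0=-dh$
and $dh(Y)=0$, which gives $i_Yd(\eta_0/h)=0$.
\end{proof}

\subsection{The linear model}\label{model}

Let $\T^m=\R^m/\Z^m$, $m\geq2$, and $d\geq0$. Put
\[
\cP=\T^m\times\R^m\times\R^d\times\R^d\ni(\theta,p,\xi,\zeta),\qquad
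\Omega=dp\wedge d\theta+d\zeta\wedge d\xi .
\]
We denote the origin by $o$ and identify a neighbourhood of $o$ with a
neighbourhood of zero in $\R^{2m+2d}$.

\begin{remark}\label{normal}
By the equivariant Darboux theorem (\cite{GS}), a free orbit of a
Hamiltonian $\T^m$-action has an invariant neighbourhood equivariantly
symplectomorphic to $\T^m\times V\subset\cP$, where $V$ is a
neighbourhood of zero in $\R^{m+2d}$. On it the moment map is $p$, up to
a constant.
\end{remark}

We fix a unit vector $\omega\in\R^m$ such that, for some
$0<\gamma\leq1$,
\begin{equation}\label{dioph}
|\nu\cdot\omega|\geq\gamma|\nu|^{1-m}\qquad
\text{for all }\nu\in\Z^m\setminus0 .
\end{equation}
One can take $\omega$ proportional to $(1,2^{1/m},\dots,2^{(m-1)/m})$,
because the norm of a non-zero algebraic integer has absolute value at
least $1$. The flow of the Hamiltonian
\[
L=\omega\cdot p
\]
is the translation $\theta\mapsto\theta+t\omega$.

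\begin{definition}
A Hamiltonian is {\bf aperiodic} if it has neither critical points nor
periodic trajectories.
\end{definition}

\section{Stopping a linear flow at one point}

All results of the paper follow from the next theorem.

\begin{theorem}\label{local}
Let $2<\sigma<2m$, and let $V$ be a neighbourhood of zero in
$\R^{m+2d}$. There is a function $H\in C^\sigma(\cP)$, smooth outside
$o$, such that:
\begin{enumerate}
\item[(i)] $H-L$ has compact support in $\T^m\times V$;
\item[(ii)] all derivatives of $H$ of order less than $\sigma$ vanish at
$o$;
\item[(iii)] $H$ has no other critical point, and no non-constant
periodic trajectory.
\end{enumerate}
\end{theorem}

The proof occupies this section. We say that a sequence of functions is
{\bf bounded in $C^\infty$} if each partial derivative, including the
one of order zero, is bounded uniformly along the sequence.

\subsection{The cohomological equation}

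For $f\in C^\infty_c(\R^m)$ and $0<r\leq1$, define a function on $\T^m$
by
\[
f_{[r]}(\theta)=r^{-m}\sum_{\nu\in\Z^m}f\big((\theta+\nu)/r\big).
\]
Its Fourier coefficients are $\hat f(r\nu)$. In the next proof the small
divisors are counted by their mutual distances, as in \cite{Rus}.

\begin{lemma}\label{cohom}
If $\int f=0$, the equation $\omega\cdot\partial_\theta w=f_{[r]}$ has a
smooth solution such that
$|\partial^\alpha w|\leq C_\alpha r^{1-m-|\alpha|}$ for all
multi-indices $\alpha$, with $C_\alpha$ independent of $r$.
\end{lemma}

\begin{proof}
Put $T=r^{1-m}$. We first show that for Schwartz functions $F$ on $\R^m$
and $A$ on $\R$,
\begin{equation}\label{sum}
\sum_{\nu\neq0}|F(r\nu)|\,|A(T\nu\cdot\omega)|
\left(1+\frac1{|T\nu\cdot\omega|}\right)\leq C,
\end{equation}
uniformly in $r$. Let $i\geq 0$. By \eqref{dioph}, the numbers
$T\nu\cdot\omega$ with $r|\nu|\leq2^i$, zero included, are at mutual
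distance at least $\gamma_i=\gamma2^{(i+1)(1-m)}$. The sum of
$|A(t)|(1+|t|^{-1})$ over the non-zero ones is therefore
$O(\gamma_i^{-2})=O(2^{2i(m-1)})$. Since $F(r\nu)=O(2^{-2im})$ for
$r|\nu|>2^{i-1}$, summing over $i$ gives \eqref{sum}.

Choose $a\in C_c^\infty((0,1))$ with $\int a=1$, put
$a_1(t)=\int_t^\infty a$, and let
\[
w'(\theta)=-\int_0^\infty a_1(t/T)\,f_{[r]}(\theta+t\omega)\,dt,\qquad
w''(\theta)=\sum_{\nu\neq0}
\frac{\hat f(r\nu)\,\hat a(-T\nu\cdot\omega)}{2\pi\sqrt{-1}\,\nu\cdot\omega}\,
e^{2\pi\sqrt{-1}\,\nu\cdot\theta}.
\]
Integrating by parts and using $\hat f(0)=0$, we find
\[
\omega\cdot\partial_\theta w'
=f_{[r]}-\frac1T\int a(t/T)f_{[r]}(\theta+t\omega)\,dt
=f_{[r]}-\omega\cdot\partial_\theta w''.
\]
Thus $w=w'+w''$ is a solution. By \eqref{sum}, $|w''|\leq CT$. Choose
non-negative test functions $f^+\geq|f|$ and $a^+$, with $a^+\geq|a_1|$
on $[0,1]$. Then, again by \eqref{sum},
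\[
|w'(\theta)|\leq\int a^+(t/T)f^+_{[r]}(\theta+t\omega)\,dt
\leq T\sum_{\nu}|\widehat{f^+}(r\nu)|\,|\widehat{a^+}(-T\nu\cdot\omega)|
\leq CT .
\]
This proves the bound for $\alpha=0$. The construction commutes with
differentiation, and
$\partial^\alpha(f_{[r]})=r^{-|\alpha|}(\partial^\alpha f)_{[r]}$, which
gives the other bounds.
\end{proof}

\subsection{A sequence of aperiodic Hamiltonians}

Given $\Lambda\geq8$, put
\[
\kappa=\frac1{2\Lambda^m},\qquad \rho=\frac1{\sqrt{8\Lambda}},\qquad
E(\theta,p,\xi,\zeta)=
\Big(\frac\theta\Lambda,\ \frac p8,\ \rho\xi,\ \rho\zeta\Big).
\]
The map $E$ is a linear contraction of $\R^{2m+2d}$.

\begin{proposition}\label{sequence}
For every sufficiently large $\Lambda$ there are smooth aperiodic
Hamiltonians $H_0=L,H_1,H_2,\dots$ on $\cP$, all equal to $L$ outside
one compact set, and open balls $B'\subset B\subset\R^{2m+2d}$ centred
at zero, such that for large $j$:
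\begin{enumerate}
\item[(i)] $H_j-H_{j-1}$ is supported in $E^jB$, and the sequence
$\kappa^{-j}(H_j-H_{j-1})\circ E^j$ is bounded in $C^\infty$;
\item[(ii)] on $B'$ we have $\kappa^{-j}H_{j-1}\circ E^j=a_jL$, for a
bounded sequence of constants $a_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: Densities on the torus.} We use the scales
\[
r_j=\Lambda^{-j},\qquad s_j=8^{-j},\qquad \lambda_j=4^{-j}r_j^{-m},
\]
which satisfy $r_js_j=\rho^{2j}$ and $s_j=\kappa^j\lambda_j$.

Fix $\phi\in C_c^\infty(\R^m)$ with $0\leq\phi\leq1$ and $\int\phi=1$,
equal to $1$ on a ball about zero of radius less than $1/2$. Take
$\Lambda$ so large that this ball contains $\Lambda^{-1}\supp\phi$. Put
$\phi_0=1$ and, for $j\geq1$, $\phi_j=\phi_{[r_j]}$ and
$\psi_j=\phi_j-\phi_{j-1}$. Then
\begin{equation}\label{nested}
\phi_{j-1}=r_{j-1}^{-m}\ \text{ on }\supp\phi_j,\qquad\text{and so}\qquad
\phi_j\leq\Lambda^m\phi_{j-1}.
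\end{equation}
Each $\psi_j$ has mean zero, and for $j\geq2$ we have
$\psi_j=f_{[r_j]}$ with $f=\phi-\Lambda^{-m}\phi(\cdot/\Lambda)$. By
Lemma \ref{cohom} (for $j=1$, by Fourier series and \eqref{dioph}),
there are smooth functions $w_j$ with
\begin{equation}\label{wj}
\omega\cdot\partial_\theta w_j=\psi_j,\qquad
|\partial^\alpha w_j|\leq C_\alpha r_j^{1-m-|\alpha|}.
\end{equation}
Define positive functions
\begin{equation}\label{tau}
\tau_j=1+\sum_{l=1}^j4^{-l}\psi_l
=\frac34\sum_{l=0}^{j-1}4^{-l}\phi_l+4^{-j}\phi_j .
\end{equation}
On the invariant torus through $o$, the flow of $H_j$ will have velocity
$\omega/\tau_j$.

\medskip

{\bf Step 2: Generating functions.} Write $x=(\theta,\xi)$ for the
positions. Decompose $p=y\omega+p'$ with $p'\in\omega^\perp$, and put
$q=(p',\zeta)$. The momenta are then $(y,q)$, and $L=y$. We introduce
new momenta $I=(c,J)$, where $c\in\R$ and
$J=(J',J'')\in\omega^\perp\oplus\R^d$. For a small $\delta\in(0,1)$, to
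be fixed in Step 4, consider the nested open sets
\[
Q_j=\big\{(x,I)\ :\ |c|<\delta\kappa^j,\ \ |J'|<s_j,\ \
|J''|<\rho^j,\ \ |\xi|<\rho^j\big\}.
\]
Note that $\theta$ is unrestricted.

Since $\kappa<1/4$, there is $g\in C_c^\infty((-1,1))$ with $g(t)=t$ for
$|t|\leq\kappa$ and $g'\geq-2\kappa$, $g'\leq1$ everywhere. Let
$\chi(J',J'',\xi)\in[0,1]$ be a smooth function with compact support in
the product of the open unit balls, equal to $1$ on the product of the
balls of radius $1/2$. Put
\[
\beta(c,J,\xi)=\delta\,g(c/\delta)\,\chi(J',J'',\xi),\qquad
\beta_j=4^{-j}\kappa^j\,
\beta\Big(\frac c{\kappa^j},\frac{J'}{s_j},\frac{J''}{\rho^j},
\frac\xi{\rho^j}\Big).
\]
Then $\beta_j$ has compact support in $Q_j$, and $\beta_j=4^{-j}c$ on
$Q_{j+1}$. Define
\[
W_j(x,I)=\sum_{l=1}^j\beta_l\,w_l(\theta),\qquad
\Phi_j(x,I)=(x,\ I+\partial_xW_j)\in\cP .
\]
Denote by $\nabla$ the component of $\partial_x$ in
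$\omega^\perp\oplus\R^d$. By \eqref{wj}, the map $\Phi_j$ is given on
$Q_j$ by
\begin{equation}\label{Phi}
y=c\,\tau_{j-1}+\beta_j\psi_j,\qquad
q=J+c\sum_{l=1}^{j-1}4^{-l}\nabla w_l+\nabla(\beta_jw_j).
\end{equation}
The same formulas without the terms containing $\beta_j$ give
$\Phi_{j-1}$ on $Q_j$. Outside a compact subset of $Q_j$ we have
$\Phi_j=\Phi_{j-1}$, and $\Phi_0$ is the identity.

\medskip

{\bf Step 3: Rescaling.} For each $j\geq1$, introduce rescaled variables
by
\begin{gather*}
\theta=r_j\tilde\theta,\qquad c=\kappa^j\tilde c,\\
(y,p',J')=s_j(\tilde y,\tilde p',\tilde J'),\qquad
(\xi,\zeta,J'')=\rho^j(\tilde\xi,\tilde\zeta,\tilde J'').
\end{gather*}
On the target of $\Phi_j$ this is the rescaling by $E^j$. The formulas
\eqref{Phi} become
\begin{equation}\label{scaled}
\tilde y=\tilde c\,t_j+\beta\tilde\psi_j,\qquad
\tilde q=\tilde J+\tilde c\,\tilde\nabla v_j
+\tilde\nabla(\beta\tilde w_j),
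\end{equation}
where $\beta=\beta(\tilde c,\tilde J,\tilde\xi)$ and
\[
t_j=\frac{\tau_{j-1}}{\lambda_j},\qquad
\tilde\psi_j=r_j^m\psi_j,\qquad
\tilde w_j=r_j^{m-1}w_j,\qquad
v_j=\frac1{\lambda_jr_j}\sum_{l=1}^{j-1}4^{-l}w_l .
\]
As functions of $\tilde\theta$, these four sequences are bounded in
$C^\infty$. For $\tilde\psi_j$ this is clear, and for $\tilde w_j$ it is
\eqref{wj}. The derivatives of $t_j$ and of $v_j$ are bounded,
respectively, by constant multiples of
\[
\sum_{l<j}\frac{\lambda_l}{\lambda_j}\qquad\text{and}\qquad
\sum_{l<j}\frac{\lambda_lr_l}{\lambda_jr_j}.
\]
Both sums are at most $1$, because
$\lambda_lr_l=(\Lambda^{m-1}/4)^l$ and $\Lambda^{m-1}\geq8$.

We also have the lower bound
\begin{equation}\label{lower}
t_j\geq t_*:=12\Lambda^{-2m}\qquad\text{on }\supp\phi_{j-1}
\supset\supp\psi_j .
\end{equation}
Indeed, for $j\geq2$, \eqref{nested} and \eqref{tau} give
$\tau_{j-1}\geq\frac34\lambda_{j-2}$ on this set, while
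$t_1=4\Lambda^{-m}$.

\medskip

{\bf Step 4: The maps $\Phi_j$ are diffeomorphisms.} We have
$-\Lambda^{-m}\leq 4^j\partial_c\beta_j\leq1$. Whichever the sign of
$\partial_c\beta_j$, \eqref{nested} and \eqref{tau} imply
\[
(\partial_c\beta_j)(\phi_j-\phi_{j-1})\geq-4^{-j}\phi_{j-1}
\geq-\tfrac14\tau_{j-1}.
\]
Hence $\partial\tilde y/\partial\tilde c\geq\frac34t_j$ on $Q_j$. The
derivatives of $\beta$ which do not involve $\tilde c$ are $O(\delta)$,
and those which involve it once are $O(1)$. Therefore the Jacobian
matrix of \eqref{scaled} has the form
\[
\frac{\partial(\tilde y,\tilde q)}{\partial(\tilde c,\tilde J)}=
\begin{pmatrix}
\partial\tilde y/\partial\tilde c& O(\delta)\,\tilde\psi_j\\
O(1)&\Id+O(\delta)
\end{pmatrix},
\]
with constants independent of $j$ and $\delta$. The upper right block
vanishes outside $\supp\psi_j$. In view of \eqref{lower}, we can fix
$\delta$ so small that the determinant is at least $t_j/2$ on $Q_j$, for
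all $j$.

By induction on $j$, the restriction of $\Phi_j$ to each fibre
$\{x=\mathrm{const}\}\cong\R^{m+d}$ is a local diffeomorphism. It is the
identity outside a compact set, hence a covering, hence a
diffeomorphism. We can now define
\[
H_j=c\circ\Phi_j^{-1}.
\]
Since $\Phi_j$ is the identity outside $Q_1$, we have $H_j=L$ there.

\medskip

{\bf Step 5: The Hamiltonians $H_j$ are aperiodic.} We compute
\[
\Phi_j^*\Omega=d(I+\partial_xW_j)\wedge dx=dI\wedge d(x+\partial_IW_j).
\]
So $x+\partial_IW_j$ and $I$ are local canonical coordinates, in which
$H_j=c$. Along any trajectory, $x+\partial_IW_j$ thus moves with the
constant velocity $(\omega,0)$. As $\partial_IW_j$ is bounded, the lift
of $\theta(t)$ to $\R^m$ is $t\omega+O(1)$. A trajectory of period
$T>0$, constant or not, would force $T\omega\in\Z^m$. This contradicts
\eqref{dioph}, since $m\geq2$.

\medskip

{\bf Step 6: Properties (i) and (ii).} The diffeomorphisms $\Phi_j$ and
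$\Phi_{j-1}$ agree outside $Q_j$. Hence they map $Q_j$ onto the same
open set $U_j$, and $H_j=H_{j-1}$ outside $U_j$. By Step 2,
\begin{equation}\label{linear}
H_{j-1}=y/\tau_{j-1}(\theta)\qquad\text{on }U_j .
\end{equation}
Together with \eqref{Phi} this gives, on $Q_j$,
\[
\kappa^{-j}(H_j-H_{j-1})\circ\Phi_j
=-\kappa^{-j}\,\frac{\beta_j\psi_j}{\tau_{j-1}}
=-\frac{\beta\tilde\psi_j}{t_j}.
\]
In the rescaled variables, the right hand side has uniformly bounded
support and, by \eqref{lower}, is bounded in $C^\infty$. On this support
the maps \eqref{scaled} are bounded in $C^\infty$ and have Jacobian at
least $t_*/2$. Hence each derivative of their inverses is uniformly
bounded on the image of the support. This proves (i), for a large enough
ball $B$.

By \eqref{nested}, $t_j$ is constant on $\supp\phi_j$, which contains a
ball about $\tilde\theta=0$ of radius independent of $j$. The constant
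$t_j(0)$ is at least $t_*$. Over this ball, $\Phi_{j-1}|_{Q_j}$ is given
by $\tilde y=t_j(0)\tilde c$,
$\tilde q=\tilde J+\tilde c\,\tilde\nabla v_j$. Solving for
$(\tilde c,\tilde J)$, we see that $U_j\supset E^jB'$ for a small ball
$B'$ independent of $j$. Now \eqref{linear} gives (ii), with
$a_j=1/t_j(0)$.
\end{proof}

\begin{corollary}\label{bounded}
On any fixed ball $B''$ centred at zero, the functions
$\kappa^{-j}H_j\circ E^j$, for large $j$, are bounded in $C^\infty$.
\end{corollary}

\begin{proof}
Choose $l$ with $E^lB''\subset B'$, and write
$H_j=H_{j-l-1}+\sum_{i=j-l}^j(H_i-H_{i-1})$. Apply (ii) to the first
term and (i) to the remaining $l+1$ terms.
\end{proof}

\subsection{Passing to the limit}

We now prove Theorem \ref{local}. Since $\sigma<2m$, we may fix
$\Lambda$ so large that Proposition \ref{sequence} applies and
\begin{equation}\label{ratio}
\kappa\rho^{-\sigma}=\frac{(8\Lambda)^{\sigma/2}}{2\Lambda^m}<1 .
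\end{equation}
The sets $E^jB$ are much thinner in $\theta$ than in $p$, and taking the
limit of the $H_j$ directly would waste derivatives. We first make these
sets round by symplectic changes of coordinates.

Let $a=(\Lambda/8)^{1/2}$, and consider the linear Hamiltonian flow
\[
A^t(\theta,p,\xi,\zeta)=(a^t\theta,a^{-t}p,\xi,\zeta).
\]
Then $A^1E=\rho\Id$. For $t\in[0,1]$ the map $A^tE$ is diagonal, with
positive entries not exceeding $1/8$. Cutting off the Hamiltonian of
$A^t$ outside $\frac12B$, we obtain a symplectomorphism $\Gamma$,
compactly supported in $B$, such that
\[
\Gamma(Ez)=\rho z\qquad\text{for }z\in B .
\]
In the same way, for a large $j_0$, there is a compactly supported
symplectomorphism $\Psi_{j_0}$ of $\cP$ equal to $A^{j_0}$ on
$E^{j_0}B$. For $j\geq j_0$ put
\[
\Gamma_j(z)=\rho^j\,\Gamma(\rho^{-j}z),\qquad
\Psi_{j+1}=\Gamma_j\circ\Psi_j,\qquad K_j=H_j\circ\Psi_j^{-1},
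\]
where $\Gamma_j$ is extended by the identity outside $\rho^jB$. The
$\Psi_j$ are symplectomorphisms, so the $K_j$ are smooth aperiodic
Hamiltonians. They equal $L$ outside one compact set.

We have $\Psi_j(E^jz)=\rho^jz$ for $z\in B$. This holds for $j=j_0$, and
if it holds for $j$, then
\[
\Psi_{j+1}(E^{j+1}z)=\Gamma_j(\rho^jEz)=\rho^{j+1}z .
\]
Since $H_{j+1}=H_j$ outside $E^jB$, it follows that $K_{j+1}=K_j$
outside $\rho^jB$, whereas for $z\in B$
\[
K_j(\rho^jz)=H_j(E^jz),\qquad
K_{j+1}(\rho^jz)=(H_{j+1}\circ E^{j+1})(E^{-1}\Gamma^{-1}z).
\]
Corollary \ref{bounded} now gives
\begin{equation}\label{Kj}
|\partial^\alpha K_j|+|\partial^\alpha K_{j+1}|
\leq C_\alpha\,\kappa^j\rho^{-j|\alpha|}\qquad\text{on }\rho^jB .
\end{equation}
By interpolation,
$\|K_{j+1}-K_j\|_{C^\sigma}\leq C(\kappa\rho^{-\sigma})^j$. By
\eqref{ratio}, the $K_j$ converge in $C^\sigma$ to a function $H$, and
\[
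H=K_j\qquad\text{outside }\rho^jB .
\]
In particular, $H$ is smooth outside $o$. Evaluating \eqref{Kj} at $o$
proves (ii).

Any other periodic trajectory of $H$, constant or not, is a compact set
which does not contain the rest point $o$. For large $j$ we then have
$H=K_j$ in a neighbourhood of it. This is impossible, because $K_j$ is
aperiodic, and (iii) follows.

Finally, $H-L$ has compact support. Replace $H$ by
\[
t^2H(\theta,t^{-2}p,t^{-1}\xi,t^{-1}\zeta),\qquad t>0 .
\]
This operation conjugates the flow and leaves $L$ unchanged. For small
$t$ it moves the support into $\T^m\times V$, which gives (i).
\hfill$\blacksquare$

\begin{remark}\label{sharp}
The exponent $2m$ has a geometric meaning. Let $d=0$, and let $H$ be any
uniform limit of functions $L\circ\Theta_j$, where the $\Theta_j$ are
symplectomorphisms supported in one compact neighbourhood $D$ of $o$.
By Step 5, our Hamiltonian is of this form. As the $\Theta_j$ preserve
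volume, the set $D\cap\{|H-H(o)|<t\}$ has volume $O(t)$. Hence
$|z|^{-2m}(H(z)-H(o))$ cannot tend to zero at $o$. So property (ii)
cannot hold for such a limit when $\sigma>2m$.
\end{remark}

\section{Reeb fields with a given number of closed orbits}

\subsection{The general statement}

By Example \ref{examples} (i), Theorem \ref{sasaki} is contained in the
following result.

\begin{theorem}\label{general}
Let $G$ be a torus of Reeb type on $(M,\eta)$, of dimension $k\geq3$,
with $b=b(G)<\infty$. Let $N\geq b$ and $2<\sigma<2k-2$. Then there are
functions $f$, arbitrarily $C^\sigma$-close to $1$, such that the Reeb
field of $f\eta$ has exactly $N$ closed orbits, and $f$ is smooth
outside $N-b$ of them. If the Reeb flow of $\eta$ is periodic, $f$ can
be chosen invariant under it.
\end{theorem}

\begin{proof}
Choose $R_0\in\Lie(G)$ close to $R$ and generating a circle $S$; in the
periodic case take $R_0=R$. The contact form $\eta_0=\eta/\eta(R_0)$ is
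$G$-invariant, is $C^\infty$-close to $\eta$, and has Reeb field $R_0$.
Write $G=S\times\T^m$, where $m=k-1\geq2$. Let $Y_\omega$ be the vector
field on $M$ given by $\omega\in\Lie(\T^m)$, and put
$\mu=\eta_0(Y_\omega)$.

The torus $G$ acts freely on an open dense subset $M^\circ$. On the
symplectic manifold $M^\circ/S$ the action of $\T^m$ is free and
Hamiltonian, and $\mu$ is the $\omega$-component of its moment map.
Choose $N-b$ orbits of this action, with disjoint neighbourhoods
$\T^m\times V_i$ as in Remark \ref{normal}. On each of them
$\mu=L+\mathrm{const}$. Let $H^{(i)}$ be the Hamiltonian given by
Theorem \ref{local} for $V_i$, and define an $S$-invariant function on
$M$ by
\[
h=1+\epsilon\Big(\mu+\sum_{i=1}^{N-b}\big(H^{(i)}-L\big)\Big),
\]
where the summands are extended by zero. The coordinates of $\omega$ are
rationally independent. Hence $R_0+\epsilon Y_\omega$ generates a dense
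subgroup of $G$ for all but countably many $\epsilon$. We take such an
$\epsilon>0$, as small as we wish, and define $f$ by $f\eta=\eta_0/h$.

Let $Y$ be the Reeb field of $f\eta$, and $U_i\subset M$ the preimage of
$\T^m\times V_i$. The complement $Z$ of $\bigcup U_i$ is compact and
$G$-invariant, and $Y=R_0+\epsilon Y_\omega$ near $Z$. Thus $Z$ and the
$U_i$ are invariant under the flow of $Y$. The set $Z$ contains all
one-dimensional $G$-orbits, so by Remark \ref{dense} it contains exactly
$b$ closed orbits of $Y$.

On $U_i$, the field $Y$ projects to $\epsilon X_{H^{(i)}}$, by Claim
\ref{lift}. A closed orbit of $Y$ in $U_i$ projects to a periodic or
constant trajectory, which must be the point $o$. Conversely, the circle
over $o$ is a closed orbit of $Y$. So each $U_i$ contains exactly one
closed orbit, and $f$ is smooth outside these $N-b$ orbits.
\end{proof}

\begin{remark}
By Theorem \ref{local} (ii), the linearized return map of each new orbit
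is the identity. These orbits disappear under a $C^\sigma$-small local
perturbation, namely when $H$ is replaced by $K_j$. This is why there is
no conflict with the theorems on non-degenerate flows in
\cite{AM,CGG1,CGG2}, nor with the homological count in \cite{Sh}.
\end{remark}

\subsection{Convex hypersurfaces and Finsler spheres}

\begin{proof}[Proof of Theorem \ref{convex}]
Apply Theorem \ref{general} to Example \ref{examples} (ii), where
$k=b=n$, and put
\[
\Sigma=\big\{\sqrt{f(z)}\,z\ :\ z\in S^{2n-1}\big\}.
\]
The Liouville form of $\R^{2n}$ restricted to $\Sigma$ pulls back to
$f\eta$. Hence the closed characteristics of $\Sigma$ correspond to the
$N$ closed Reeb orbits. As $f$ is $C^2$-close to $1$, the second
fundamental form of $\Sigma$ is positive definite. As $f$ is invariant
under the Hopf action, $\Sigma=-\Sigma$.
\end{proof}

Katok's Finsler metrics on $S^n$ have exactly $2\ell$ closed geodesics,
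where $\ell=\lfloor(n+1)/2\rfloor$ and geodesics are counted with
orientation (\cite{Ka1}). In finite smoothness, every larger number
occurs as well.

\begin{corollary}
Let $n\geq3$ and $N\geq2\ell$. There is a strongly convex Finsler metric
of class $C^{2\ell-1}$ on $S^n$ with exactly $N$ closed geodesics.
\end{corollary}

\begin{proof}
Apply Theorem \ref{general} to Example \ref{examples} (iii), with
$2\ell-1<\sigma<2\ell$. The hypersurface
$\{f(p)p:|p|=1\}\subset T^*S^n$ is fibrewise strongly convex. By Legendre
duality it is the unit cosphere bundle of a Finsler metric of the same
smoothness, whose geodesic flow is the Reeb flow of $f\eta$.
\end{proof}

\section{Periodic points of Hamiltonian diffeomorphisms}

Theorem \ref{maps} is the case $X=\C P^m$, $b=m+1$, of our last result.

\begin{theorem}
Let $X$ be a compact connected symplectic manifold with an effective
Hamiltonian action of $\T^m$, $m\geq2$, having $b<\infty$ fixed points.
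Let $N\geq b$ and $2<\sigma<2m$. Then there is a Hamiltonian
$F\in C^\sigma(X)$, smooth outside $N-b$ points, whose time-one map has
exactly $N$ periodic points, all of them fixed.
\end{theorem}

\begin{proof}
Let $\mu$ be the $\omega$-component of the moment map. Choose disjoint
neighbourhoods $\T^m\times V_i$ of $N-b$ free orbits and Hamiltonians
$H^{(i)}$ as in the proof of Theorem \ref{general}. Put
\[
F=\epsilon\Big(\mu+\sum_{i=1}^{N-b}\big(H^{(i)}-L\big)\Big),
\]
where $\epsilon>0$ is such that
$1,\epsilon\omega_1,\dots,\epsilon\omega_m$ are rationally independent.

On the complement of the chosen neighbourhoods, the time-one map is the
action of the element $\epsilon\omega\in\T^m$, which generates a dense
subgroup. A periodic point there has a finite $\T^m$-orbit, so it is one
of the $b$ fixed points of the action. A periodic point in
$\T^m\times V_i$ lies on a periodic or constant trajectory of $H^{(i)}$.
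By Theorem \ref{local}, the only such point is $o$, and it is fixed.
\end{proof}

\end{document}
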